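\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm,fullpage,mdframed}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{invariant}[theorem]{Invariant}
\newtheorem{question}[theorem]{Question}\newcommand{\eps}{\varepsilon}
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\poly}{\operatorname{poly}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\Frame}{\mathsf{Frame}}
\newcommand{\Alarm}{\mathsf{Alarm}}
\newcommand{\Product}{\mathsf{Product}}
\newcommand{\Learn}{\mathsf{Learn}}
\newcommand{\Estimate}{\mathsf{Estimate}}
\newcommand{\Send}{\mathsf{Send}}
\newcommand{\Receive}{\mathsf{Receive}}
\newcommand{\NewPhase}{\mathsf{NewPhase}}

\title{Adversarially Robust Subspace Embeddings and Regression\\ on Turnstile Streams in Near-Optimal Space}
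\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We consider numerical linear algebra on turnstile streams, where an adversary who sees every output increases and decreases the entries of a tall $n\times d$ matrix $A$. On a fixed stream, $\tilde O(d^2)$ bits suffice for a subspace embedding and for least squares regression. Known algorithms for adaptive streams pay an extra polynomial in $n$, the stream length, or the condition number. We remove this cost. In $d^2\cdot\poly(\log N,1/\eps)$ bits, where $N$ bounds the dimensions, the stream length and the updates, we maintain (1) a $(1\pm\eps)$ spectral approximation of $A^\top A$ and (2) a $(1+\eps)$-approximate least squares solution, both up to an inverse-polynomial ridge term. The dependence on $d$ is optimal. The algorithm runs in polynomial time and needs no random oracle or cryptographic assumption.

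We build on the estimator-corrector-learner framework that Gribelyuk, Lin, Woodruff, Yu and Zhou introduced for $F_2$, which is the case $d=1$. For matrices, the corrector must reveal about $d^2$ bits about a sketch with about $d$ rows, too many for a union bound. We design a learner that spreads this leakage evenly over all directions, and we prove that a Gaussian sketch survives such leakage.
\end{abstract}

\section{Introduction}
Many large datasets are tall matrices whose entries change over time. In the turnstile model of Clarkson and Woodruff \cite{CW09}, a matrix $A\in\mathbb Z^{n\times d}$ starts at zero and receives $m$ updates. The update $(i_t,j_t,\Delta_t)$ adds the possibly negative integer $\Delta_t$ to entry $(i_t,j_t)$. We write $A_t$ for the matrix after $t$ updates. Since $n$ may be far larger than $d$, the algorithm can afford to store neither a column nor the list of updates.

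The basic primitive in this model is a \emph{subspace embedding}, a summary from which $\|Ay\|$ can be estimated for all $y\in\R^d$ at once. It yields the singular values of $A$ and approximate solutions to least squares problems. The classical construction stores $SA$ for a random $S$ with about $d$ rows \cite{Sar06,CW09}, which takes $\tilde O(d^2)$ bits at constant accuracy. Its analysis requires $A$ to be independent of $S$. This fails when the fitted model influences later data.

\paragraph{Adversarial robustness.}
The model of Ben-Eliezer, Jayaram, Woodruff and Yogev \cite{BJWY22} allows such feedback. In each round an adversary chooses an update, knowing all earlier outputs, and the algorithm then publishes a new output. The adversary is computationally unbounded but does not see the algorithm's memory or coins.

\begin{definition}
An algorithm maintains an \emph{adversarially robust $(\eps,\lambda)$-subspace embedding} with failure probability $\delta$ if, against every adversary, with probability at least $1-\delta$ its outputs $M_t\in\R^{d\times d}$ satisfy
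\[(1-\eps)(A_t^\top A_t+\lambda I)\preceq M_t\preceq(1+\eps)(A_t^\top A_t+\lambda I)\qquad\text{for all }t\in[m].\]
\end{definition}

Our space bound is polylogarithmic in $1/\lambda$. Whenever $\sigma_{\min}(A_t)^2\ge\lambda/\eps$, the output is a purely multiplicative $(1\pm3\eps)$-approximation of $A_t^\top A_t$.

\paragraph{Insertion-only streams.}
When whole rows arrive one at a time, the problem is well understood. The matrix $A^\top A$ can then be kept exactly, and even row sampling is robust, with a cost logarithmic in the condition number \cite{BHM21,JPW23}. These methods do not apply to entry updates, because the effect of one update on $A^\top A$ depends on the rest of its row.

\paragraph{Insertion-deletion streams.}
A fixed linear sketch of small dimension can be broken adaptively, already for $d=1$ \cite{HW13,GLW25}. Generic defenses \cite{BJWY22,HKM20} and their adaptations to regression \cite{CSW23,FFL25} pay a polynomial in the number of adaptive rounds. Gribelyuk, Lin, Woodruff, Yu and Zhou \cite{GLW26a} recently solved the case $d=1$ in polylogarithmic space. Later work treats other small frequency moments \cite{GLW26b} and the dependence on $\eps$ \cite{GLL26}; see also the monograph \cite{WZ26}.

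These estimators are real-valued. By polarization they approximate each entry of $A^\top A$ additively. A spectral approximation obtained in this way costs a polynomial in the condition number, which the adversary can make polynomial in $m$. We know of no earlier robust algorithm for this problem with space $\poly(d,\log(nm))$.

\begin{mdframed}
\begin{question}\label{q:main}
Can subspace embeddings and least squares solutions be maintained on adaptive turnstile streams in the $\tilde O(d^2)$ space that suffices on fixed streams?
\end{question}
\end{mdframed}

\subsection{Our Contributions}
We answer Question~\ref{q:main} positively. Throughout, $\eps,\delta,\lambda\in(0,1)$, and $N$ is an upper bound on $n,d,m,\max_t|\Delta_t|,1/\eps,1/\delta$ and $1/\lambda$.

\begin{theorem}\label{thm:main}
An adversarially robust $(\eps,\lambda)$-subspace embedding can be maintained with failure probability $\delta$ in $d^2\cdot\poly(\log N,1/\eps)$ bits, including all random seeds. The total running time is $\poly(N)$.
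\end{theorem}

For regression, the stream also updates a response vector $b\in\mathbb Z^n$.

\begin{theorem}\label{thm:reg}
There is an adversarially robust algorithm using $d^2\cdot\poly(\log N,1/\eps)$ bits that, with probability $1-\delta$, outputs at every time $t$ a vector $\hat y_t$ with
\[\|A_t\hat y_t-b_t\|^2\le(1+\eps)\min_y\big(\|A_ty-b_t\|^2+\lambda(1+\|y\|^2)\big).\]
The term involving $\lambda$ can be dropped at all times when $\sigma_{\min}([A_t,b_t])\ge1/N$. For a small constant $\eps$, $\Omega(d^2)$ bits are necessary, even on fixed streams and even if accuracy is required only at such times.
\end{theorem}

The lower bound is standard and applies to Theorem~\ref{thm:main} as well. Both theorems are therefore optimal up to $\poly(\log N,1/\eps)$ factors. The degree of this polynomial is large, and we do not determine the best dependence on $\eps$. We also do not remove the ridge term for matrices with exponentially small singular values.

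\subsection{Technical Overview}

\paragraph{Estimator, corrector and learner.}
We first describe the idea of \cite{GLW26a} in matrix form. Write $A=Z+D$, where $Z$ is a prefix of the stream and $D$ is the current suffix. A sketch started in mid-stream has fresh randomness but sees only $D$. A \emph{learner} builds an approximation $\hat Z$ of $Z$ out of past values of $D$. Put $R=Z-\hat Z$ and $V=D+\hat Z$, so that $A=R+V$. The \emph{estimator} outputs $R^\top R+V^\top V$. The first term rarely changes, and the second is obtained recursively from fresh sketches. A \emph{corrector} uses an old sketch to check that the cross term $R^\top V$ is small. When it is not, the suffix is correlated with $R$, and the learner can improve $\hat Z$.

\paragraph{The obstacle.}
For $d=1$ there are polylogarithmically many corrections per sketch, so a union bound over transcripts protects it. For general $d$, the adversary can force about $d$ corrections, one direction at a time. Each must name a direction in $\R^d$. The transcript then has about $d^2$ bits, and the union bound asks for $d^2$ rows and $d^3$ space. Restarting the recursion after every correction, as in \cite{GLW26a}, would lose another factor of $d$.

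\paragraph{Spreading the leakage.}
We find a bad direction by a noisy power iteration. Each step reveals a noisy product $Q^\top S^\top Sx$, where $Q$ is a normalized copy of $V$ and $x$ is a residual vector. Using the same $x$ many times with different $Q$ would expose the vector $S^\top Sx$, which the sketch distorts. Our learner rules this out. It projects $Z$ onto the span of \emph{all} vectors seen in past iterations. The matrix of queried vectors $x$ is then a triangular truncation of a matrix of small norm, which gives
\[\textstyle\sum_j x_jx_j^\top\preceq\poly(\log N,1/\eps)\cdot I .\]
This is a mistake bound that holds in every direction separately.

\paragraph{Robustness.}
Under this condition, we show that $\tilde O(d)$ Gaussian rows suffice. We do not count bits. The gradient in $S$ of the log-likelihood of the transcript turns out to have small \emph{operator} norm. A Gaussian interpolation then shows that, given the transcript, $S$ embeds subspaces almost as well as a fresh matrix.

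\paragraph{Recursion and derandomization.}
Each correction has rank one, and the level below absorbs it without restarting. A restart happens only after $\tilde\Theta(d)$ corrections. Finally, we replace the Gaussian matrices by Nisan's generator, following Indyk \cite{Ind06}. Here a union bound over $\tilde O(d^2)$-bit transcripts is affordable, because it increases the seed length and not the number of rows.

\paragraph{Earlier ideas used.}
Besides \cite{GLW26a}, we use computation paths \cite{BJWY22}, the noisy power method \cite{HP14}, and the dyadic bound for triangular truncation \cite{KP70}. Protecting randomness with noise comes from adaptive data analysis \cite{DFH15,HKM20}, as does reasoning about the posterior \cite{JLN20}. The interpolation is of Maurey--Pisier type \cite{Pis86}, and comparing a measure with a Gaussian through the gradient of its log-density is a known theme \cite{Eld18}. To our knowledge, the new ingredients are Lemmas~\ref{lem:product} and~\ref{lem:spread} and the way they fit together.

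\section{Sketches under Adaptive Queries}\label{sec:sketch}
We write $\|\cdot\|$ for the Euclidean and operator norms, and $\|Y\|_{q}=(\E|Y|^q)^{1/q}$ for a real random variable $Y$. The letter $C$ denotes a sufficiently large absolute constant. For $\eta\in(0,1)$, a matrix $S\in\R^{r\times n}$ is \emph{$\eta$-good} for a subspace $\cU$ if
\[|\langle Sx,Sy\rangle-\langle x,y\rangle|\le\eta\|x\|\|y\|\qquad\text{for all }x,y\in\cU.\]
It suffices to check this for $x=y$. A \emph{Gaussian sketch} has independent $\mathcal N(0,1/r)$ entries. We recall three standard results.

\begin{theorem}\label{thm:known}
\begin{enumerate}
\item[(a)] \cite{DS01} For a Gaussian sketch $S$ and a fixed $k$-dimensional subspace, with probability at least $1-2e^{-t^2/2}$ every unit vector $x$ in the subspace has $|\|Sx\|-1|\le(\sqrt k+t)/\sqrt r$.
\item[(b)] \cite{CW09} Let $S$ have $C\log(1/\beta)$-wise independent uniform entries $\pm1/\sqrt r$, with $r\ge C\eta^{-2}\log(1/\beta)$. For a fixed unit vector $x$, we have $|\|Sx\|^2-1|\le\eta$ with probability at least $1-\beta$.
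\item[(c)] \cite{Nis92} For $J\le2^s$, there is a generator of $J$ bits with seed length $O(s\log J)$ that fools every read-once branching program of width $2^s$ to within $2^{-s}$. Each output bit is computable in time $\poly(s)$ and space $O(s\log J)$.
\end{enumerate}
\end{theorem}

An \emph{analyst} is an arbitrary interactive strategy whose coins are independent of the sketch and of any noise. In the proofs we fix these coins. We consider three kinds of queries. The first two are handled by known arguments; see \cite{SWYZ21} and \cite{BJWY22}, respectively.

\begin{lemma}[Images]\label{lem:frame}
Let $S$ be a Gaussian sketch with $r\ge Ck/\eta^2$. An analyst adaptively asks for $Sx$ for at most $k$ vectors $x$, and then names a subspace of dimension at most $k$. With probability at least $1-2e^{-k}$, $S$ is $\eta$-good for it.
\end{lemma}
\begin{proof}
Append a basis of the subspace to the queries and orthonormalize the sequence. Pad it to a fixed length $\min(n,2k)$. Each vector is determined by the images of the earlier ones and is orthogonal to those vectors. By rotational invariance, the images are independent $\mathcal N(0,I/r)$ vectors. Apply Theorem~\ref{thm:known}(a) to the matrix they form.
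\end{proof}

\begin{lemma}[Rare bits]\label{lem:alarm}
An analyst names up to $J\ge2$ subspaces of dimension at most $k$. After each, it receives a bit that may depend on $S$ arbitrarily, and it stops after the $k$-th one. Let $S$ be as in Theorem~\ref{thm:known}(b), with accuracy $\eta/2$ and $\log(1/\beta)=Ck\log J$. With probability at least $1-e^{-k}$, $S$ is $\eta$-good for all named subspaces.
\end{lemma}
\begin{proof}
There are at most $J(J+1)^k$ histories, and each determines one subspace. Take a union bound over a $\frac14$-net, of size at most $9^k$, of the unit sphere of each.
\end{proof}

The third kind of query needs a new argument. We begin with a tail bound.

\begin{lemma}\label{lem:columns}
Let $g_1,\dots,g_k\sim\mathcal N(0,I_d)$ be independent, with $d\le k$. Let $Q_j$ be a matrix with $\|Q_j\|\le1$ that is determined by $g_1,\dots,g_{j-1}$ and independent randomness. Then
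\[\Pr\big[\|[Q_1g_1,\dots,Q_kg_k]\|>t\big]\le8^ke^{-t^2/16}.\]
\end{lemma}
\begin{proof}
For $g\sim\mathcal N(0,1)$ and $s>\omega^2$, we have
\[\E e^{(y+\omega g)^2/2s}=(1-\omega^2/s)^{-1/2}e^{y^2/(2(s-\omega^2))}.\]
Fix a unit vector $c\in\R^k$. Put $y_j=\sum_{i\le j}c_iQ_ig_i$ and $s_j=1+\sum_{i\le j}c_i^2$. Applying the identity along the at most $d$ singular directions of $c_jQ_j$ shows that $s_j^{-d/2}e^{\|y_j\|^2/2s_j}$ is a supermartingale. Hence $\E e^{\|y_k\|^2/4}\le2^{d/2}$. Now use Markov's inequality and a union bound over a $\frac12$-net of $5^k$ vectors $c$.
\end{proof}

\begin{lemma}[Noisy products]\label{lem:product}
Let $q\ge2$ and $k\ge\max\{d,4q\ln(n+2)\}$. Let $S$ be a Gaussian sketch with $r\ge C\eta^{-2}(k+\tau/\sigma^2)$. An analyst makes at most $k$ adaptive queries $(Q_j,x_j)\in\R^{n\times d}\times\R^n$, which always satisfy
\[\textstyle\|Q_j\|\le1\qquad\text{and}\qquad\sum_jx_jx_j^\top\preceq\tau I.\]
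It receives $a_j=Q_j^\top S^\top Sx_j+\sigma g_j$ for independent $g_j\sim\mathcal N(0,I_d)$. It then names at most $k$ subspaces of dimension at most $k$. With probability at least $1-e^{-q}$, $S$ is $\eta$-good for all of them.
\end{lemma}
\begin{proof}
Pad with zero queries so that there are exactly $k$. The transcript $a=(a_1,\dots,a_k)$ determines the queries and the named subspaces. Add to these subspaces the column space of each $Q_j$ and the span of the $x_j$. Let $\psi(Y)$ be the maximum of $|\|Yx\|-1|$ over unit vectors $x$ in any of them. For fixed $a$, the function $\psi$ is $1$-Lipschitz in the operator norm. Let $G$ be a Gaussian sketch independent of everything else. By Theorem~\ref{thm:known}(a), $\|\psi(G)\|_q=O(\sqrt{k/r})$.

\emph{Step 1: interpolation.} Given $a$, the density of $S$ is proportional to $\exp(-\frac r2\|S\|_F^2+h(S))$, where
\[h(S)=-\frac1{2\sigma^2}\sum_j\|a_j-Q_j^\top S^\top Sx_j\|^2 .\]
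Let $\Gamma=\|\nabla h(S)\|$ be the operator norm of its gradient. We claim that
\begin{equation}\label{eq:interp}
\|\psi(S)\|_q\le\|\psi(G)\|_q+\|\Gamma\|_q/r .
\end{equation}
Convolving $\psi$ with a smooth bump function preserves its Lipschitz constant and approximates it uniformly. So in proving \eqref{eq:interp} we may assume that $\psi$ is smooth with bounded derivatives. Put $f=\psi^q$ and $S_\alpha=\alpha S+\sqrt{1-\alpha^2}\,G$. Conditioned on $a$, integration by parts gives
\begin{align*}
r\,\E\langle\nabla f(S_\alpha),S\rangle&=\alpha\,\E\Delta f(S_\alpha)+\E\langle\nabla f(S_\alpha),\nabla h(S)\rangle,\\
r\,\E\langle\nabla f(S_\alpha),G\rangle&=\sqrt{1-\alpha^2}\,\E\Delta f(S_\alpha).
\end{align*}
There are no boundary terms, since $h\le0$ and all other factors grow polynomially. As $\frac{d}{d\alpha}S_\alpha=S-\frac{\alpha}{\sqrt{1-\alpha^2}}G$, the Laplacian terms cancel in the derivative of $\E f(S_\alpha)$. Averaging over $a$ and using the Lipschitz property and H\"older's inequality,
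\[\frac{d}{d\alpha}\E f(S_\alpha)=\frac1r\E\langle\nabla f(S_\alpha),\nabla h(S)\rangle\le\frac qr\,\E[\psi(S_\alpha)^{q-1}\Gamma]\le\frac qr\|\psi(S_\alpha)\|_q^{q-1}\|\Gamma\|_q .\]
Thus $\frac d{d\alpha}\|\psi(S_\alpha)\|_q\le\|\Gamma\|_q/r$, and integrating over $[0,1]$ proves \eqref{eq:interp}.

\emph{Step 2: the gradient.} Let $X=[x_1,\dots,x_k]$, so $\|X\|\le\sqrt\tau$. We have
\[\nabla h(S)=\frac1\sigma\Big([SQ_jg_j]_j\,X^\top+SX\,[Q_jg_j]_j^\top\Big).\]
By the definition of $\psi$, $\|SX\|\le(1+\psi(S))\sqrt\tau$ and $\|SQ_j\|\le1+\psi(S)$. With $\bar Q_j=SQ_j/\max(1,\|SQ_j\|)$, it follows that
\[\Gamma\le\frac{\sqrt\tau}{\sigma}(1+\psi(S))\,\Theta,\qquad\text{where }\Theta=\|[\bar Q_jg_j]_j\|+\|[Q_jg_j]_j\|.\]
Both $Q_j$ and $\bar Q_j$ are determined by $S,g_1,\dots,g_{j-1}$. By Lemma~\ref{lem:columns}, $\Pr[\Theta>20\sqrt k]\le e^{-k}$ and $\|\Theta\|_{4q}=O(\sqrt k)$. Also $\|1+\psi(S)\|_{4q}=O(\sqrt n)$, because $\psi(S)\le1+\|S\|$. Splitting on the event $\Theta>20\sqrt k$,
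\[\|(1+\psi(S))\Theta\|_q\le20\sqrt k\,(1+\|\psi(S)\|_q)+O(\sqrt{nk})\,e^{-k/2q}=O(\sqrt k)(1+\|\psi(S)\|_q).\]

\emph{Step 3: conclusion.} Substituting into \eqref{eq:interp},
\[\|\psi(S)\|_q\le O\big(\sqrt{k/r}\big)+O\Big(\frac{\sqrt{\tau k}}{r\sigma}\Big)(1+\|\psi(S)\|_q).\]
The left side is finite, and $\sqrt{\tau k}/\sigma\le k+\tau/\sigma^2$. Our choice of $r$ therefore gives $\|\psi(S)\|_q\le\eta/10$. By Markov's inequality, $\psi(S)\le\eta/3$ with probability at least $1-e^{-q}$, and then $S$ is $\eta$-good for every subspace in the list.
\end{proof}

\section{Subspace Embedding Algorithm}\label{sec:alg}
We first describe and analyze the algorithm with true Gaussian matrices. They are replaced by short seeds at the end of the section.

\paragraph{Parameters.}
Assume that $N$ is a sufficiently large power of two, and let $L=\log_2N$. Set
\[\gamma=\frac{\eps}{100L},\qquad p=40L,\qquad\eta=\frac{\gamma^2}{100p},\qquad\beta=N^{-30},\qquad\rho=N^{-40}=2^{-p},\qquad\zeta=N^{-100}.\]
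Let $\theta$ be the largest power of two that is at most $\gamma^2/8$. Set
\[\sigma=\frac{\theta}{\sqrt d+10\sqrt L},\quad B=\frac{64p^2}{\theta^2},\quad K=Bd,\quad k=20BK,\quad\tau=10Bp(2+\log_2k)^2 .\]
The recursion has height $H=\lceil\log_Bm\rceil\le L$, and each sketch has $r=\Theta(\eta^{-2}(kL+\tau/\sigma^2))$ rows. Both $k$ and $r$ are $d\cdot\poly(L/\eps)$. We also use the crude bounds $B\le N^5$, $k\le N^{12}$, $r\le N^{14}$ and $\sigma\ge N^{-4}$.

\paragraph{Algorithm description.}
At any time there is one live \emph{node} at each level $H,\dots,0$, and each is the parent of the next. A node is responsible for a matrix
\[V=D+\textstyle\sum wb^\top .\]
Here $D$ is the sum of the stream updates since the node was created, and the sum is over the \emph{corrections} $(w,b)$ sent by its parent. The root is created at the start and gets no corrections, so its matrix is $A$. We write $V'$ and $D'$ for the matrices of the child. Except at level $0$, these matrices are held only through sketches.

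A node of level at least $1$ draws three sketches when it is created. The matrices $S_1$ and $S_3$ are Gaussian, and $S_2$ is as in Lemma~\ref{lem:alarm} with $J=N^{22}$. They affect the algorithm only through three oracles:
\begin{itemize}
\item $\Frame(x)$ returns $S_1x+\zeta g$.
\item $\Alarm(F,Q)$ returns $1$ if $\|F^\top S_2^\top S_2Q\|>1.6\gamma$ and $0$ if this norm is below $1.4\gamma$. In between, either bit is allowed.
\item $\Product(Q,x)$ returns $Q^\top S_3^\top S_3x+\sigma g$.
\end{itemize}
Each $g$ is a fresh standard Gaussian vector, and the answers of $\Frame$ and $\Product$ are rounded to multiples of $\zeta$.

We append $N^{22}$ coordinates to $\R^n$ that the stream never touches. To \emph{register} a vector $x$, a node takes an unused standard basis vector $e$ among these and calls $\Frame(x+\rho e)$. We call $x+\rho e$ the registered vector and $e$ its \emph{tag}. No other vector registered by that node will involve $e$, so tags keep all linear systems well conditioned.

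Let $\Phi$ agree with $S_1$ except on the node's own tags, where it is defined so that each registered vector is mapped exactly to its $\Frame$ answer. Put
\[[x,y]=\langle\Phi x,\Phi y\rangle\qquad\text{and}\qquad|x|=\|\Phi x\|.\]
On the span of the registered vectors, this inner product can be computed from the oracle answers alone.

The life of a node is divided into \emph{phases}, one for each child. The vectors registered in a phase are \emph{targets}, which are to be learned, and \emph{helpers}, which are built from $D'$. Let $\cW$ be the span of the helpers accepted in the phase, and let $\cX$ be the span of $\cW$ and the targets. With respect to $[\cdot,\cdot]$, let $\cR$ be the orthogonal complement of $\cW$ in $\cX$, and let $\Pi$ and $P$ be the orthogonal projections onto $\cW$ and $\cR$. The node also keeps a matrix $Z$ whose $d$ columns are combinations of targets. We write $R=(I-\Pi)Z$.

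\begin{mdframed}
\textbf{Main loop.} At time $t$, add the update to $D$ in every live node and output the root's $\Estimate$. Then the highest node whose level $\ell\ge1$ satisfies $B^{\ell-1}\mid t$ calls $\NewPhase$.

\medskip\noindent
$\NewPhase$. Discard all descendants, targets and helpers. Create a child with $V'=0$. Register the columns of $V$ as targets, and let $Z$ be the matrix of these targets. Every node of level at least $1$ also calls $\NewPhase$ when it is created.

\medskip\noindent
$\Receive(w,b)$. Add $wb^\top$ to $V$. At level at least $1$, register $w$ to get a target $z$, add $zb^\top$ to $Z$, and call $\Send(\Pi z,b)$.

\medskip\noindent
$\Send(w,b)$, for $w\in\cW$. If the child has already received $K$ corrections, call $\NewPhase$ and drop the remaining corrections of the old phase. Otherwise round $b$ and the helper coefficients of $w$ to dyadic rationals, moving each vector by at most $\rho$, and call the child's $\Receive$.
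\end{mdframed}

\paragraph{The $\Estimate$ subroutine.}
This subroutine is the estimator and the corrector. It uses the child's estimate to normalize $V'$ before testing the cross term.

\begin{mdframed}
$\Estimate$. At level $0$, return $V^\top V+\lambda I$. Otherwise repeat:
\begin{enumerate}
\item Let $M'$ be the child's $\Estimate$. Choose a dyadic $d\times d$ matrix $T$ with $\frac14I\preceq T^\top M'T\preceq\frac12I$, and let $Q=V'T$.
\item Let the columns of $F$ be a $[\cdot,\cdot]$-orthonormal basis of $\cR$.
\item If $\Alarm(F,Q)=0$, return a symmetric dyadic matrix within $\rho$ of $M'+(\Phi R)^\top\Phi R$. Otherwise call $\Learn$.
\end{enumerate}
\end{mdframed}

\paragraph{The $\Learn$ subroutine.}
This subroutine searches for a combination of the columns of $Q$ that is correlated with $\cR$. Every iterate becomes a helper, including the unsuccessful ones.

\begin{mdframed}
$\Learn$. Set $x_0=0$.
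\begin{enumerate}
\item For $i=1,\dots,p$, with $\cW$, $\cX$ and $P$ held fixed:
\begin{enumerate}
\item Let $v_i=\Product(Q,x_{i-1})/(4\theta)$.
\item Register $D'Tv_i$ to get a helper $w_i$, and let $x_i=Pw_i$.
\item If $|x_i|>\theta$, leave the loop.
\end{enumerate}
\item For each new helper $w_i$ in order, let $h=(I-\Pi)w_i/|(I-\Pi)w_i|$, accept $w_i$ into $\cW$, and call $\Send(h,(\Phi Z)^\top\Phi h)$.
\end{enumerate}
\end{mdframed}

\paragraph{Algorithm analysis.}
At an oracle call, let $\cU$ be the span of the vectors registered in the current phase (including one being registered), their tags, and the columns of $V'$. A \emph{fault} is one of the following events.
\begin{enumerate}
\item[(F1)] At an oracle call, $S_1$ or the sketch of the called oracle is not $\eta$-good for $\cU$.
\item[(F2)] A noise vector $g\in\R^j$ has $\|g\|>\sqrt j+10\sqrt L$.
\item[(F3)] The exceptional event defined in the proof of Lemma~\ref{lem:learn} occurs.
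\end{enumerate}
The next five statements concern the execution before the first fault. During that time
\[\|\Phi-S_1\|\le\sqrt k\cdot O(\zeta\sqrt r)/\rho\le\rho,\]
so $\Phi$ is $2\eta$-good for $\cU$. In particular, $|\cdot|$ and $\|\cdot\|$ agree on $\cU$ within a factor $1.1$. Hence $\|F\|\le1.1$, and $\|\Pi x\|\le2\|x\|$ on $\cU$.

We first show that the matrices of a node and its child differ by $R$, up to a negligible error.

\begin{invariant}\label{inv:decomp}
The columns of $V'-D'$ lie in $\cW$. Whenever no correction is in transit,
\[\|V-D'-Z\|\le N^{-20}\qquad\text{and}\qquad\|V'-D'-\Pi Z\|\le N^{-20}.\]
The matrix $V$ and both vectors of every received correction have norm at most $N^6$.
\end{invariant}
\begin{proof}
The first claim holds because every correction uses a combination of accepted helpers. For the others, we show by induction on the depth $j=H-\ell$ that the norms are at most $U_j=10^jN^2\le N^6$. Any sum of stream updates has norm at most $N^2$, which covers the root.

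The matrix $V-D'-Z$ consists of the tag terms of the targets. Its norm is at most $\rho+K\rho U_j\le N^{-20}$, and hence $\|Z\|\le3U_j$.

At the start of a phase, $V'-D'=\Pi Z=0$. A received correction adds $(\Pi z)b^\top$ to $\Pi Z$, and an accepted helper adds $h(\Phi h)^\top\Phi Z$. These are exactly the corrections that are sent, before rounding. Their vectors have norm at most $6U_j$, so at most $U_{j+1}$ after rounding. The total rounding error is at most $3K\rho U_{j+1}\le N^{-20}$. Finally, $\|V'\|\le N^2+2\|Z\|+1\le U_{j+1}$.
\end{proof}

Next, we show that errors add across levels. Write $M\approx_\alpha G$ if $e^{-\alpha}G\preceq M\preceq e^\alpha G$.

\begin{lemma}[Accuracy]\label{lem:acc}
Every matrix $M$ returned at level $\ell$ satisfies $M\approx_{12\gamma\ell}V^\top V+\lambda I$. In $\Estimate$, we always have $\|Q\|\le1$ and $\|T\|\le\lambda^{-1/2}$.
\end{lemma}
\begin{proof}
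Level $0$ is exact. For $\ell\ge1$, let $G'=V'^\top V'+\lambda I$. By induction, $M'\approx_\alpha G'$ with $\alpha=12\gamma(\ell-1)\le\frac12$. Thus $\frac17I\preceq T^\top G'T\preceq I$, which gives the bounds on $Q$ and $T$.

When $\Alarm$ returns $0$, we have $\|F^\top Q\|\le1.6\gamma+1.1\eta\le2\gamma$. Fix $y\in\R^d$. Since $Ry\in\cR$, we can write $Ry=Fc$ with $\|c\|=|Ry|$. Also $V'y=QT^{-1}y$, and $\|T^{-1}y\|^2\le7y^\top G'y$. Hence
\[2|\langle Ry,V'y\rangle|\le4\gamma\cdot1.1\|Ry\|\sqrt{7y^\top G'y}\le6\gamma\big(\|Ry\|^2+y^\top G'y\big).\]
By Invariant~\ref{inv:decomp}, $\|V-(R+V')\|\le\gamma\sqrt\lambda$. Therefore
\[V^\top V+\lambda I\approx_{3\gamma}(R+V')^\top(R+V')+\lambda I\approx_{7\gamma}R^\top R+G'\approx_{\alpha+\gamma}(\Phi R)^\top\Phi R+M'\approx_\gamma M.\qedhere\]
\end{proof}

We now analyze the power iteration. Its two halves use different sketches, so the iterated matrix is only close to symmetric.

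\begin{lemma}[Progress]\label{lem:learn}
Consider a call to $\Learn$, and let $\Pi$ be the projection at its start. Every new helper satisfies $|(I-\Pi)w_i|\le2$, and the loop ends with $|x_i|>\theta$. The fault (F3) for this call has probability at most $\beta$, conditioned on the sketches and the past.
\end{lemma}
\begin{proof}
Let $E=F^\top Q$, $E_1=(\Phi F)^\top\Phi Q$ and $E_3=(S_3F)^\top S_3Q$. All three are fixed before the noise of this call is drawn. The alarm implies $\mu:=\|E\|^2\ge\gamma^2$. We have $\|E\|\le1.1$, $\|E_1-E\|\le2.2\eta$ and $\|E_3-E\|\le1.1\eta$. So $Y=E_3^\top E_1$ satisfies $\|Y-E^\top E\|\le4\eta\le\mu/(4p)$. For $j\le p$, expanding the power gives $\|Y^j-(E^\top E)^j\|\le(e^{1/4}-1)\mu^j$, and thus
\begin{equation}\label{eq:powers}
\mu^j/2\le\|Y^j\|\le2\mu^j .
\end{equation}

Write $x_i=Fu_i$, so that $\|u_i\|=|x_i|$. Whenever $v_i$ is computed, $\|u_{i-1}\|\le\theta$, and therefore
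\[4\theta\|v_i\|\le\|E_3\|\theta+\sigma\|g_i\|+\rho\le4\theta .\]
Hence $\|v_i\|\le1$. Let $e$ be the tag of $w_i$. By Invariant~\ref{inv:decomp}, $w_i-(Qv_i+\rho e)\in\cW$. This gives $|(I-\Pi)w_i|\le|Qv_i+\rho e|\le2$. Since $F$ is $[\cdot,\cdot]$-orthogonal to $\cW$, it also gives $\|u_i-E_1v_i\|\le2\rho$. With $v_0=0$, we obtain
\[4\theta v_i=Yv_{i-1}+\sigma g_i+\xi_i,\qquad\|\xi_i\|\le4\rho .\]

Imagine that $g_1,\dots,g_p$ are all drawn at the start. Let $\Lambda=\mu/(4\theta)\ge2$, and let $y$ be a top left singular vector of $Y^{p-1}$. The variable
\[\chi=\Big\langle y,\ \sum_{i=1}^p(Y/4\theta)^{p-i}\sigma g_i\Big\rangle\]
is a centered Gaussian. Define (F3) as the event that $|\chi|$ is less than $\beta$ times its standard deviation. This has probability at most $\beta$. By \eqref{eq:powers}, the standard deviation is at least $\sigma\Lambda^{p-1}/2$.

Suppose that $v_p$ is computed. Unroll the recurrence. By \eqref{eq:powers}, the terms $\xi_i$ contribute at most $16\rho\Lambda^{p-1}$ to $4\theta v_p$. Since $\beta\sigma\ge64\rho$,
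\[4\theta\|v_p\|\ge\Lambda^{p-1}(\beta\sigma/2-16\rho)\ge2^{p-1}\cdot16\rho=8 .\]
This contradicts $\|v_p\|\le1$. So the loop was left earlier, with $|x_i|>\theta$.
\end{proof}

Each successful helper shrinks the volume of the unlearned part of the targets. This bounds the work done by a node.

\begin{lemma}[Bounded iterations]\label{lem:count}
Every node has at most $2B$ phases. It makes fewer than $k$ calls to each of $\Frame$, $\Product$ and $\Learn$, and always $\dim\cU\le k$. In total there are at most $N^8$ nodes and $N^{22}$ oracle calls.
\end{lemma}
\begin{proof}
Fix a phase. Let $G$ be the $[\cdot,\cdot]$-Gram matrix of the vectors $(I-\Pi)z$ over all $s$ current targets $z$. These vectors span $\cR$. Their combination with coefficient vector $c$ has entries $\rho c$ on the tags of the targets. Hence $\det G\ge(\rho^2/2)^s$. Adding a target $z$ multiplies $\det G$ by at most $|z|^2\le\rho^{-2}$.

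Consider the last helper $w$ of a call to $\Learn$, with $\Pi$ and $P$ as at the start of the call. Let $h=(I-\Pi)w/|(I-\Pi)w|$. By Lemma~\ref{lem:learn}, $|Ph|\ge\theta/2$. Accepting $w$ alone would replace $G$ by $G-yy^\top$, where $y_z=[z,h]$. This multiplies the determinant by $1-y^\top G^{-1}y=1-|Ph|^2\le1-\theta^2/4$. Accepting the other helpers as well can only decrease $G$ further. So the number of calls to $\Learn$ in the phase is at most
\[\frac4{\theta^2}\cdot s\ln(2/\rho^4)\le\frac{16ps}{\theta^2}.\]

Suppose the node receives at most $d$ corrections during the phase. Then $s\le2d$, and it sends at most $d+32p^2d/\theta^2\le K$ corrections. So $\Send$ can end a phase only if more than $d$ corrections were received in it. A node receives at most $K=Bd$ corrections in its life, so this happens fewer than $B$ times. A node of level $\ell$ lives within an aligned block of $B^\ell$ updates, so the main loop ends at most $B$ of its phases. This gives at most $2B$ phases.

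A phase has at most $d+K$ targets and $K+p$ helpers. Each call to $\Product$ or $\Learn$ produces a helper. The bounds involving $k$ follow. There are at most $2(2B)^H\le2N^2B\le N^8$ nodes. Finally, the number of $\Alarm$ calls at any one level is at most $m$ plus the total number of $\Learn$ calls.
\end{proof}

The next lemma verifies the hypothesis of Lemma~\ref{lem:product}. It is the reason we keep every iterate as a helper.

\begin{lemma}[Spectral mistake bound]\label{lem:spread}
The vectors $x$ that a node submits to $\Product$ satisfy $\sum xx^\top\preceq\tau I$.
\end{lemma}
\begin{proof}
Fix a phase and an index $i\in[p]$. Orthogonality and projections refer to $[\cdot,\cdot]$. Let $\cW_j\subseteq\cX_j$ be the spaces at the start of the $j$-th call to $\Learn$. Both increase with $j$. Let $h_j$ be the component orthogonal to $\cW_j$ of the helper $w_i$ of that call, or $0$ if there is no such helper. Then $h_j\in\cW_{j+1}\cap\cW_j^\perp$, so the $h_j$ are pairwise orthogonal. By Lemma~\ref{lem:learn}, $|h_j|\le2$.

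Let $x^{(j)}$ be the vector $x_i$ of the $j$-th call. It is the projection of $h_j$ onto $\cX_j$. Let $P_s$ project onto $\cX_s\cap\cX_{s-1}^\perp$, with $\cX_0=\{0\}$. For any coefficients $c_j$,
\[\sum_jc_jx^{(j)}=\sum_{s\le j}c_jP_sh_j .\]
Group the pairs $s<j$ by the most significant binary digit in which $s-1$ and $j-1$ differ, and let the pairs $s=j$ form one more group. There are at most $2+\log_2k$ groups. Each is a union of rectangles $I\times I'$ in which the sets $I$ are pairwise disjoint, as are the sets $I'$. The $P_s$ have orthogonal ranges, so the contribution of one group has squared length
\[\sum_{I\times I'}\Big|\Big(\sum_{s\in I}P_s\Big)\sum_{j\in I'}c_jh_j\Big|^2\le\sum_jc_j^2|h_j|^2\le4\|c\|^2 .\]
Thus $\|\sum_jc_jx^{(j)}\|\le2.2(2+\log_2k)\|c\|$, and so $\sum_jx^{(j)}x^{(j)\top}\preceq5(2+\log_2k)^2I$. Sum over the $p$ indices and the at most $2B$ phases.
\end{proof}

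We can now prove the main theorem.

\medskip\noindent\textbf{Theorem~\ref{thm:main} (restated).} \emph{An adversarially robust $(\eps,\lambda)$-subspace embedding can be maintained with failure probability $\delta$ in $d^2\cdot\poly(\log N,1/\eps)$ bits, including all random seeds. The total running time is $\poly(N)$.}

\begin{proof}
Stop the execution just before any step that would violate a bound of Lemma~\ref{lem:count}, the bound $\|Q\|\le1$, or Lemma~\ref{lem:spread}. Number the nodes in order of creation, and fix one oracle of one node. The adversary, the rest of the algorithm and all other oracles together form an analyst for it. Indeed, every vector in the algorithm is determined by the stream and the oracle answers. In particular, this analyst knows each subspace $\cU$ and knows when to stop.

We may therefore apply Lemma~\ref{lem:frame} to $S_1$ at each call, Lemma~\ref{lem:alarm} to $S_2$, and Lemma~\ref{lem:product} with $q=30L$ to $S_3$. The ambient dimension is at most $2N^{22}$ and $k\ge p^4$, so the condition on $k$ holds. These lemmas bound (F1). Gaussian concentration bounds (F2), and Lemma~\ref{lem:learn} bounds (F3). By a union bound, the stopped execution has a fault with probability $O(N^{22}\beta)\le\delta/2$.

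If there is no fault, Lemmas~\ref{lem:acc}, \ref{lem:count} and~\ref{lem:spread} show that the execution is never stopped. Every output then satisfies $M_t\approx_{12\gamma H}A_t^\top A_t+\lambda I$, and $12\gamma H\le\eps/2$. This proves correctness with true Gaussian matrices.

\paragraph{Derandomization.}
We implement $\Frame$ and $\Product$ so that, for every analyst making at most $k$ queries of norm $N^{O(1)}$, the law of the answers changes by at most $N^{-10}$ in total variation.

First, the noise in each coordinate has standard deviation at least the grid spacing $\zeta$. So a noisy value lies within $\zeta'$ of a rounding boundary with probability $O(\zeta'/\zeta)$, whatever the sketch is. Numerical errors of size $\zeta'=N^{-C}$ therefore change no answer, except with probability $N^{-11}$. This lets us generate each Gaussian as a bounded dyadic number from $O(L)$ random bits. It also lets us switch between any two evaluation methods that are accurate to $\zeta'$.

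Next, fix the analyst's coins and the noise. There are $2^{O(krL)}$ possible answer sequences, and each determines all the queries. For a fixed sequence, a read-once branching program can check whether the oracle returns exactly that sequence. It reads the sketch row by row. While reading a row $s$, it accumulates $\langle s,x_j\rangle$ for all $j$, and for $\Product$ also $Q_j^\top s$. For $\Frame$ it then checks the corresponding coordinate of each answer. For $\Product$ it adds $\langle s,x_j\rangle Q_j^\top s$ to a running total, which it checks at the end. This takes $O(krL)$ bits of memory.

By Theorem~\ref{thm:known}(c), a seed of $O(krL^2)$ bits changes the probability of each sequence by at most $2^{-CkrL}$. Summing over sequences gives the claim. We replace the at most $2N^8$ Gaussian oracles one at a time, now also stopping before any query whose norm exceeds the polynomial bounds that hold in the absence of faults. The law of the execution changes by at most $2N^{-2}\le\delta/2$.

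\paragraph{Space complexity.}
For each of its sketches, a node stores the images of
\begin{itemize}
\item the columns of $D$ and $D'$,
\item the helpers of its parent's current phase, and
\item the vectors it has registered in its own current phase.
\end{itemize}
A helper of the parent has the form $Dy+\rho e$, so its image can be computed when it is created, although the node's sketch is younger than the parent's. The node also stores the $\Frame$ answers and the coefficients that express $V$, $V'$ and $Z$. Every oracle query is a known combination of the stored vectors. This is $O(kr)$ numbers. A node of level $0$ sees at most one stream update, so its $V$ has at most $K+p+1$ nonzero rows and is stored explicitly.

These numbers are stored exactly, in $O(L)$ bits each. A helper is $D'Tv+\rho e$, where $D'$ is an integer matrix and $T$ and $v$ have $O(L)$-bit entries. Its norm is at most $N^3$, so $\Send$ needs only precision $\zeta$. Because of the tags, the helper coefficients of a vector $w$ are at most $\|w\|/\rho$. Targets are built from $D$ and such rounded corrections. Thus bit lengths grow neither with time nor with depth.

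The remaining quantities, such as $F$, $P$ and $T$, come from the $\Frame$ answers and $M'$ by products, inverses and inverse square roots. The matrix of $\Frame$ answers in a phase has singular values in $[\rho/2,N^{O(1)}]$, and $M'$ has eigenvalues in $[\lambda/2,N^{O(1)}]$. So these quantities can be computed to accuracy $N^{-C}$ in polynomial time with $O(kr)$ numbers of $\poly(L)$ bits. This accuracy suffices for the oracles and for each rounding step. The algorithm aborts if it would exceed any of these bounds, which happens only in the failure event already counted.

There are $H+1$ live nodes, so the space is $kr\cdot\poly(L)=d^2\cdot\poly(L/\eps)$ bits. By Lemma~\ref{lem:count}, the total time is $\poly(N)$.
\end{proof}

\section{Least Squares Regression}
The output of Theorem~\ref{thm:main} is accurate for all vectors at once, so anything computed from it is robust as well. We use this to prove Theorem~\ref{thm:reg}. The lower bound is an encoding argument in the style of \cite{CW09}. We include it to show that well-conditioned inputs are already hard.

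\begin{proof}[Proof of Theorem~\ref{thm:reg}]
Apply Theorem~\ref{thm:main} to $[A,b]$ with accuracy $\eps/8$ and ridge $\lambda'=\min\{\lambda,\eps/(8N^2)\}$. For $y\in\R^d$, write $\bar y=(y,-1)$. Then $\bar y^\top M_t\bar y$ is within a factor $1\pm\eps/8$ of
\[\|A_ty-b_t\|^2+\lambda'(1+\|y\|^2).\]
Output a vector that minimizes $\bar y^\top M_t\bar y$ to within a factor $1+\eps/8$. This gives the first guarantee. If $\sigma_{\min}([A_t,b_t])\ge1/N$, the ridge term is at most $\frac\eps8\|A_ty-b_t\|^2$ for every $y$. Since $(1+\eps/8)^3/(1-\eps/8)\le1+\eps$, the second guarantee follows.

For the lower bound, let $d$ be even and $s=\lceil\sqrt d\rceil$. Let $Y$ be a uniformly random $\frac d2\times\frac d2$ sign matrix, so that $\|Y\|=O(s)$ with probability $0.99$. The stream first builds
\[A=\begin{pmatrix}sI&Y\\0&sI\\0&0\end{pmatrix}\in\mathbb Z^{(d+1)\times d}.\]
It then sets $b=(0,se_j,s)$ for $j=1,\dots,d/2$ in turn. At these times $\sigma_{\min}([A,b])=\Omega(s)$, and the optimum is $y^*=(-Ye_j/s,\,e_j)$, with cost $s^2$.

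A $(1+\eps)$-approximate solution has $\|A(\hat y-y^*)\|^2\le\eps s^2$, and hence $\|\hat y-y^*\|^2=O(\eps)$. Its signs determine all but $O(\eps d)$ entries of column $j$ of $Y$. The updates to $b$ do not depend on $Y$. So for small constant $\eps$, the memory state after building $A$ allows $99\%$ of $Y$ to be recovered with constant probability. By Fano's inequality, this state has $\Omega(d^2)$ bits.
\end{proof}

\paragraph{Applications.}
The same output $M_t$ gives the following guarantees at all times against an adaptive adversary.
\begin{itemize}
\item \emph{Constrained and penalized regression.} The argument above applies with any constraint set and any nonnegative penalty, such as the LASSO penalty. Both may be chosen after seeing $M_t$.
\item \emph{Singular values.} By the Courant--Fischer theorem, the $i$-th eigenvalue of $M_t$ is $(1\pm\eps)(\sigma_i(A_t)^2+\lambda)$ for every $i$.
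\item \emph{Principal components.} Let $P_j$ project onto the top $j$ eigenvectors of $M_t$. It minimizes $\operatorname{tr}((I-P)M_t)$ over rank-$j$ projections $P$, so
\[\|A_t-A_tP_j\|_F^2\le\frac{1+\eps}{1-\eps}\Big(\sum_{i>j}\sigma_i(A_t)^2+d\lambda\Big).\]
For $j\ll d$, we leave open whether $\tilde O(dj)$ bits suffice.
\end{itemize}

\end{document}
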